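# Smooth Radially Symmetric Solutions of the Relativistic Euler Equations with Synge Energy that Reach the Speed of Light

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the relativistic Euler equations in two and three space dimensions, closed by the Synge energy of a monatomic or diatomic gas. We construct $C^\infty$ solutions without vacuum whose Lorentz factor becomes infinite in finite time. No shock forms: at the singular time the flow is smooth except at one point. These implosions are not self-similar, and their rates form an infinite-dimensional family. The central temperature can be prescribed as $|t|^{-\beta}/L(t)$, where $\beta=(d-1)/(3+\sqrt3)$ and $L$ ranges over a large class of slowly varying functions. For $d=3$ the Lorentz factor then grows like $L^{3/4+o(1)}$. We also find the exact limit of the family: for $d=3$, the choice $L=|\ln|t||^{\alpha}$ is realized by a smooth radial isentropic flow if and only if $\alpha>2/3$.

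## 1 Introduction

The relativistic Euler equations describe a perfect fluid that is too fast or too hot for Newtonian mechanics. For a rarefied gas, kinetic theory supplies the constitutive equation. This is the energy of Synge [20], extended to polyatomic gases by Pennisi and Ruggeri [16]. The state space has a boundary with no classical counterpart, because the velocity must remain below that of light. It is natural to ask whether a smooth flow can reach this boundary.

Guo and Tahvildar-Zadeh [8] and Pan and Smoller [15] proved that smooth solutions can break down, but their arguments do not identify the singularity. Three mechanisms have been proposed [15, 7]: shock formation, concentration of mass, and violation of the subluminal condition. Shock formation was established by Christodoulou [5].

Smooth implosions, in which the density becomes infinite, were constructed for the classical equations by Merle, Raphaël, Rodnianski and Szeftel [14]; see also [1, 4]. They are self-similar, and smoothness singles out special values of the similarity exponent. The closest result to ours is that of Shao, Wei and Zhang [19], who found a smooth self-similar implosion of the relativistic equations with linear pressure law. Its Lorentz factor is bounded. For $p=e/3$ they also showed that a self-similar profile which is regular up to the light cone has temperature exponent strictly below $\beta=(d-1)/(3+\sqrt3)$. An unbounded Lorentz factor appears in the converging shocks of Hidalgo and Mendoza [9], but those flows are discontinuous and solve the equations in an ultra-relativistic approximation.

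For the Synge energy, the Riemann problem was solved by Ruggeri, Xiao and Zhao [18]. Ruggeri, Thein and Xiao [17] constructed the radial self-similar flows with constant initial pressure and radial velocity. These flows are bounded.

In this work we show that a smooth radial flow of a Synge gas can reach the speed of light in finite time. More precisely, we prescribe the temperature at the centre, with the critical exponent $\beta$ and a slowly varying correction, and we obtain a $C^\infty$ flow whose velocity tends to that of light along the backward light cone of the singularity (Theorem 1). For corrections of logarithmic size we give a necessary and sufficient condition (Theorem 2). To our knowledge, these are the first smooth solutions without vacuum in which the Lorentz factor blows up, and the first $C^\infty$ implosions of a given gas with a continuum of rates.

The idea is as follows. A self-similar implosion generally has only finitely many derivatives across its backward sound cone, and this number grows as the exponent approaches its critical value. In the classical case this threshold is central to [14] and to the instability theorem of Cicortas, Rodnianski and Sandine [6]. We let the effective exponent tend to the critical value during the collapse, so that the loss of regularity disappears. Continua of blow-up rates are known for wave maps, at finite regularity, from Krieger, Schlag and Tataru [11].

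The proof solves the equations outward from the centre, using a maximum principle for the scaling derivatives of the Riemann invariants. It also uses Riccati equations in the manner of Lax [12]; see [3] for radial relativistic flows. Goursat problems solved against the direction of time were used for the classical equations in [2].

Sections 2 and 3 recall the equations and the Synge energy. Section 4 introduces variables adapted to the light cone. Section 5 contains the main theorem and its proof, and Section 6 proves that the condition on the rate is sharp. The Appendix constructs the solution near the centre.

## 2 Governing equations

We take the speed of light equal to one. Let $d\in\{2,3\}$ and $k=d-1$. For a radial flow with density $\rho$, pressure $p$, energy $e$, radial velocity $u$ and Lorentz factor $\Gamma=(1-u^2)^{-1/2}$, the equations are

$$
\begin{aligned}
&\partial_t(\rho\Gamma)+r^{-k}\partial_r(r^k\rho\Gamma u)=0,\\
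&\partial_t\big((e+p)\Gamma^2u\big)+r^{-k}\partial_r\big(r^k(e+p)\Gamma^2u^2\big)+\partial_rp=0,\\
&\partial_t\big((e+p)\Gamma^2-p\big)+r^{-k}\partial_r\big(r^k(e+p)\Gamma^2u\big)=0.
\end{aligned}\tag{1}
$$

A solution always has $\rho>0$, $p>0$ and $|u|<1$ at every point of its domain. Regularity at $r=0$ is understood in Cartesian coordinates.

We consider flows of constant entropy. With the rapidity $\varphi=\operatorname{artanh}u$ and the enthalpy $f=(e+p)/\rho$, classical solutions of (1) are then exactly those of

$$
\partial_t(\rho\cosh\varphi)+r^{-k}\partial_r(r^k\rho\sinh\varphi)=0,\qquad
\partial_t(f\sinh\varphi)+\partial_r(f\cosh\varphi)=0.\tag{2}
$$

## 3 Constitutive equations and Synge energy at high temperature

Let $\gamma=mc^2/(k_BT)$ be the coldness and $\Theta=1/\gamma$ the dimensionless temperature. In the unified form of [17, 18],

$$
p=\frac{\rho}{\gamma},\qquad e=\rho\Big(\frac3\gamma+h_i(\gamma)\Big),\qquad h_i=\frac{K_i}{K_{i+1}}.\tag{3}
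$$

Here $K_i$ is the modified Bessel function of the second kind, $i=1$ for a monatomic gas, and $i=0$ for a diatomic gas. The sound speed is $\lambda=e_p^{-1/2}$, the derivative being taken at constant entropy. It is proved in [18] that $e_p>3$ for all $\gamma>0$, so $0<\lambda<1/\sqrt3$.

On an isentrope, the Gibbs relation gives $d\ln\rho=(\gamma h_i'-3/\gamma)\,d\gamma$ and $\lambda^2=d\ln f/d\ln\rho$. Put $\theta=\ln\Theta$. The series for $K_i$ show that $h_i$ is holomorphic and $O(|\gamma\ln\gamma|)$ as $\gamma\to0$ with $\operatorname{Re}\gamma>0$. Hence, as $\operatorname{Re}\theta\to\infty$ with $|\operatorname{Im}\theta|\le1$,

$$
\frac{d\ln\rho}{d\theta}=3+O(|\gamma|),\qquad \frac{d\ln f}{d\theta}=1+O(|\gamma|).\tag{4}
$$

Define $w$ by $dw=\lambda\,d\ln\rho$, normalized so that $w=\sqrt3\,\theta+O(\gamma)$. We regard the following as functions of $w$:

$$
\kappa=\frac{1-\lambda}{1+\lambda},\qquad b_\pm=\frac{k\lambda}{1\mp\lambda},\qquad B=b_+-b_-,\qquad \Lambda=\kappa^{-2}-1 .
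$$

Note that $b_-=\kappa b_+=k(1-\kappa)/2$. As $w\to\infty$,

$$
\kappa\to\kappa_0=2-\sqrt3,\qquad b_-\to b=\frac{k}{1+\sqrt3},\qquad B\to k,\qquad \Lambda\to\Lambda_0=6+4\sqrt3 .\tag{5}
$$

By (4) and Cauchy's estimates, the errors in (5) and all their derivatives are $O(e^{-w/2})$. Moreover $b_-\le b$ for all $w$. We also set

$$
\beta=\frac b{\sqrt3}=\frac{d-1}{3+\sqrt3},\qquad \mu=1+\frac{k}{\Lambda_0},\qquad \nu=\frac{\sqrt3}{\mu}.
$$

Thus $\nu=3/2$ for $d=3$, and $\nu=6(2-\sqrt3)$ for $d=2$.

## 4 Radial symmetry and light-cone variables

The characteristic form of (2) is

$$
\big[(\cosh\varphi\pm\lambda\sinh\varphi)\partial_t+(\sinh\varphi\pm\lambda\cosh\varphi)\partial_r\big](w\pm\varphi)=-\frac{k\lambda\sinh\varphi}{r}.\tag{6}
$$

The singularity will be at $(t,r)=(0,0)$. For $t\le0$ put

$$
s=-\ln(|t|+r),\qquad \xi=\frac{|t|-r}{|t|+r}.
$$

The axis $r=0$ is $\xi=1$, the backward light cone is $\xi=0$, and the slice $t=0$ is $\xi=-1$. Let

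$$
z=w-\varphi,\qquad y=w+\varphi,\qquad E=e^{y-z}=\frac{1+u}{1-u},\qquad F=\frac{1-E}{1-\xi}.
$$

Applied to $s$, the operators in (6) give $e^{s-\varphi}(1\mp\lambda)$. Dividing by these factors, we obtain

$$
D_-z=b_-F,\qquad D_+y=b_+F,\tag{7}
$$

where

$$
D_-=\partial_s+(\xi-\kappa E)\partial_\xi,\qquad D_+=\partial_s+(\xi-E/\kappa)\partial_\xi .
$$

We call the integral curves of $D_-$ *incoming* and those of $D_+$ *outgoing*. The words "forward" and "backward" refer to $s$.

We shall use the quantities

$$
\zeta=\frac{\xi}{E},\quad G=\frac{E}{1-\xi},\quad Z=z-bs,\quad P=z_s,\quad Q=y_s,\quad M=-\kappa Ez_\xi,\quad N=-\frac{E}{\kappa}\,y_\xi .
$$

Then $1-F=G(1-\zeta)$, and (7) reads

$$
P=b_-F+(\zeta/\kappa-1)M,\qquad Q=b_+F-(1-\kappa\zeta)N.\tag{8}
$$

Direct computation gives

$$
\begin{aligned}
&D_+z=b_-F+\Lambda M, && D_+\xi=-E(1/\kappa-\zeta),\\
&D_+\ln(1/E)=\Lambda M-BF, && D_+\zeta=\zeta(1-BF+\Lambda M)-1/\kappa,\\
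&D_+F=G\big[\Lambda M-F(B+1/\kappa-\zeta)\big],
\end{aligned}\tag{9}
$$

and

$$
D_-\xi=E(\zeta-\kappa),\qquad D_-\ln E=BF-(1-\kappa^2)N.\tag{10}
$$

Differentiating (7) in $s$ and using $F_s=G(P-Q)$, we find

$$
\begin{aligned}
D_-P&=(P-Q)(M+b_-G)+w_s\,(b_-'F-\kappa'M/\kappa),\\
D_+Q&=(P-Q)(N+b_+G)+w_s\,(b_+'F+\kappa'N/\kappa).
\end{aligned}\tag{11}
$$

By (8), for $-1\le\xi<1$,

$$
(1-\kappa\zeta)(N+b_+G)=b_+\frac{1-\kappa\xi}{1-\xi}-Q\ \ge\ b_-+\frac B2-Q.\tag{12}
$$

Finally, put

$$
H=1-(\partial_s+\xi\partial_\xi)\ln E=1-BF+N-M .
$$

Differentiating (7) in $\xi$ and using $EF_\xi=G(F+\kappa N-M/\kappa)$ gives

$$
\begin{aligned}
-D_-M&=(H-b_-G)M+\kappa b_-G(F+\kappa N)+\mathcal R,\\
-D_+N&=HN+\kappa^{-1}b_+G(F+\kappa N-M/\kappa)+\mathcal R,
\end{aligned}\tag{13}
$$

and

$$
[D_-,D_+]=-\widetilde H\,(D_+-D_-),\qquad \widetilde H=H+\mathcal R.\tag{14}
$$

Each $\mathcal R$ denotes $\kappa'(w)$ times a polynomial of degree at most two in $F,M,N$, with coefficients that are smooth functions of $\kappa$.

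## 5 Main result and proof

We call a function $\ell$ *admissible* if it is holomorphic in a half-strip $\{\operatorname{Re}s>s_*,\ |\operatorname{Im}s|<1\}$, is real for real $s$, and satisfies $\ell'(s)\to0$ uniformly as $\operatorname{Re}s\to\infty$. Examples are $\alpha\ln s$, $\ s/\ln s$, and $s^{\alpha}$ with $0<\alpha<1$.

**Theorem 1.** *Let $d\in\{2,3\}$, let the gas be monatomic or diatomic, and fix a value of the entropy. Let $\ell$ be admissible, and suppose that one of the following conditions holds for real $s\to\infty$:*

- **(L1)** $\ \liminf\,\nu\ell(s)/\ln s>1$;
- **(L2)** $\ \ell'(s)=O(1/s)$ *and* $\int^\infty e^{-\nu\ell(s)}\,ds<\infty$.

*Then there exist $t_0<0$ and a radial solution of (1), (3) with that constant entropy, which has the following properties.*

1. *It is $C^\infty$ on $([t_0,0]\times\mathbb R^d)\setminus\{(0,0)\}$ and equals a constant state at rest outside a ball.*
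2. *Its temperature at the centre is exactly*
$$
\Theta(t,0)=|t|^{-\beta}\exp\big(-\ell(\ln(1/|t|))\big).\tag{15}
$$
3. *On the cone $r=|t|$ one has $u\to-1$ as $t\uparrow0$, and*
$$
\ln\Gamma(t,|t|)=\Big(\frac\nu2+o(1)\Big)\,\ell(\ln(1/|t|)).\tag{16}
$$

The proof occupies the rest of this section. Subsections 5.1 and 5.2 contain the a priori estimates. Subsection 5.3 constructs solutions on truncations of the light cone, and Subsection 5.4 passes to a smooth limit. Subsection 5.5 continues the limit up to $t=0$.

On the axis, (15) means

$$
z=y=bs-g(s),\tag{17}
$$

where $g-\sqrt3\,\ell$ and its derivative decay exponentially. In particular $g'\to0$ and $g/\mu=\nu\ell+o(1)$. Under either hypothesis $g\to\infty$, but Subsections 5.1 and 5.2 use only $g'\to0$.

We first fix a small $\delta>0$ and then a large $s_0$. In Subsections 5.1–5.3 and 5.5, the constants $c,C>0$ are independent of $\delta$, of $s_0$ and of the truncation. We write $\mathcal O_a$ for the outgoing characteristic that leaves the axis at $s=a\ge s_0$. We regard $a$ as a function of position, so that $D_+a=0$.

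### 5.1 Estimates along outgoing characteristics

**Lemma 1.** *Consider an initial arc of $\mathcal O_a$ in $\xi\ge0$ on which $|P-b|\le\varepsilon\le\delta$ and $-\delta\le M\le6$. On this arc,*

$$
\kappa_0<F<1,\qquad 0\le\zeta\le1,\qquad 1-F\le E\le1,\qquad w\ge s/5,\tag{18}
$$

$$
\ln(1/E)=\Lambda_0(s-a)+O\big(1+\varepsilon(s-a)\big),\tag{19}
$$

$$
Z+g(a)=\mu\ln(1/E)+O\big(1+\varepsilon(s-a)\big).\tag{20}
$$

*Proof.* As long as $w\ge s/6$, the errors in (5) are $O(\delta)$. On the axis we have $E=\zeta=1$, $P=Q$ and $F=E_\xi=M/\kappa-\kappa N$. Hence (8) gives

$$
F=\frac{(1+\kappa)P}{(1-\kappa)(k+1)}\in(0.31,\,0.43),\qquad 0<M<1\qquad\text{on the axis}.\tag{21}
$$

Suppose that $F$ reaches $1$. Then $\zeta=1$ and $M=O(\delta)$ by (8), so $D_+F<0$ by (9).

Suppose that $F$ reaches $\kappa_0$. Then $(\zeta/\kappa-1)M=(1-\kappa_0)b+O(\delta)$. Since $M\ge-\delta$ and $0\le\zeta\le1$, this forces $\zeta>\kappa$ and $M\ge\kappa_0b-O(\delta)$. Therefore

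$$
G^{-1}D_+F\ge\kappa_0\big(\Lambda_0b-k-2\sqrt3\big)-O(\delta)=\kappa_0\big(k(2+\sqrt3)-2\sqrt3\big)-O(\delta)>0 .
$$

So $F$ stays in $(\kappa_0,1)$, and the bounds on $\zeta$ and $E$ follow from the definitions. Also

$$
2D_+w=(b_-+b_+)F+\Lambda M\ge\sqrt3\,k\kappa_0-O(\delta)>2/5 .
$$

Since $w\ge a/5$ on the axis, (18) follows by continuity. The errors in (5) are then $O(e^{-s/10})$.

By (9), $D_+\xi\le-2E$, so $\int E\,ds\le1/2$. By (8),

$$
|\zeta-\kappa_0|\,|M|\le C(\varepsilon+E+e^{-s/10}).
$$

As $D_+\zeta\le-2+C|M|$, it follows that

$$
\tfrac12D_+\big((\zeta-\kappa_0)|\zeta-\kappa_0|\big)\le-2|\zeta-\kappa_0|+C(\varepsilon+E+e^{-s/10}).
$$

Hence $\int_a^s|\zeta-\kappa_0|\le C(1+\varepsilon(s-a))$. Now (9) also gives

$$
D_+\zeta=\kappa_0\big(D_+\ln(1/E)-\Lambda_0\big)+O\big(|\zeta-\kappa_0|+e^{-s/10}\big),
$$

and integration proves (19). Integrating $D_+y=b_+F$ yields

$$
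y=bs-g(a)+k(s-a)+O(1).
$$

Since $z=y+\ln(1/E)$, (20) follows from (19). ∎

The proof uses only relations along the arc itself. It therefore applies also to data prescribed on a characteristic, and it allows finitely many jumps of $M$ and $P$.

From (18), (10) and $b_-\le b$ we obtain $D_-Z=b_-F-b\le-bE(1-\zeta)$. Therefore

$$
D_-(Z-b\xi)\le-b(1-\kappa)E.\tag{22}
$$

### 5.2 A maximum principle

Consider a continuous solution on a compact set $\Omega\subset\{\xi\ge0\}$. We assume that it is $C^2$, apart from jumps of derivatives across finitely many incoming characteristics. Statements on such curves refer to both one-sided values. The quantities $N$ and $Q$ do not jump, by (10) and (8).

We call $\Omega$ *determinate* if from each of its points:

- the outgoing characteristic can be followed backward in $\Omega$ to the axis, with $a\ge s_0$;
- the incoming characteristic can be followed forward in $\Omega$ to a designated boundary portion $\Sigma$, which includes the part of the axis in $\Omega$.

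**Lemma 2.** *Let $\Omega$ be determinate, let $0\le M\le5$ on $\Sigma$, and suppose that in $\Omega$*

$$
|P-b|\le\delta,\qquad |Q-b|\le\delta,\qquad -\delta\le M\le6,\qquad s-a\le\delta s.\tag{23}
$$

*Then $0\le M\le5$ in $\Omega$. Moreover, for each $a_1\ge s_0$,*

$$
\sup_{\Omega\cap\{a\ge a_1\}}\max(|P-b|,|Q-b|)\le\sup_{\Sigma\cap\{a\ge a_1\}}|P-b|+e^{-a_1/40}.\tag{24}
$$

*Proof.* Lemma 1 and (8) give

$$
G\ge E\ge e^{-s/20},\qquad -C\delta\le N\le3,\qquad F+\kappa N\ge1/4 .\tag{25}
$$

The terms $\mathcal R$ and the last terms in (11) are $O(e^{-s/10})$. The first equation in (13) therefore implies

$$
-D_-M\ge(H-b_-G)M+cE.\tag{26}
$$

Thus $M\ge0$ propagates backward from $\Sigma$. Where $M=5$ we have $H\le-1$, and (13) gives $-D_-M<0$. Thus $M\le5$ propagates backward as well.

It follows that $M+b_-G>0$, and (12) gives $N+b_+G>0$. On the axis $D_-a=1+\kappa$, and by (14), $D_+(D_-a)=-\widetilde HD_-a$. Hence

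$$
D_-a\ge e^{-C(s-a)}\ge e^{-s/80}.
$$

Let $\omega=e^{-a/40}-e^{-s/20}$. Then $0\le\omega\le e^{-a/40}$. Both $D_+\omega$ and $-D_-\omega$ are at least $ce^{-s/20}$, so they dominate the last terms in (11).

Consider the maximum of $\max(P,Q)-\omega$ over $\Omega\cap\{a\ge a_1\}$. If it is attained by $P$ at a point outside $\Sigma$, then $P\ge Q$ there, and (11) gives $D_-(P-\omega)>0$. Moving forward along the incoming characteristic gives a contradiction.

If it is attained by $Q$ off the axis, then $D_+(Q-\omega)<0$ there. Moving backward along the outgoing characteristic again gives a contradiction.

Since $P=Q$ on the axis, the maximum is a value of $P-\omega$ on $\Sigma$. The same argument applies to $(-P,-Q)$, and (24) follows. ∎

### 5.3 Truncated problems inside the light cone

The following lemma is proved in the Appendix.

**Lemma 3.** *There is $\xi_1\in(3/4,1)$ such that (2), (17) has a solution in a neighbourhood of the strip $\{s\ge s_0,\ \xi_1\le\xi\le1\}$, analytic in Cartesian coordinates. On the strip $|E-1|\le1/10$, and each derivative of $(z,y)$ of positive order with respect to $(s,\xi)$ is bounded.*

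Both families of characteristics cross $\xi=\xi_1$ transversally. For each large $n$ we extend this solution in three stages. At every stage the incoming characteristics are followed backward until they meet $\mathcal O_{s_0}$.

**(I)** Let $X_1$ be the point where $\mathcal O_n$ crosses $\xi=\xi_1$. Solve the Cauchy problem with data on $\xi=\xi_1$ toward decreasing $\xi$. Together with the strip, this fills the triangle bounded by the axis, by $\mathcal O_{s_0}$, and by the incoming characteristic through $X_1$.

**(II)** Continue $\mathcal O_n$ beyond $X_1$ by solving the ordinary differential equations for $D_+\xi$, $D_+y$, $D_+z$ in (7) and (9). In these equations $M$ may be chosen freely. First take

$$
M=\frac{b+1/n-b_-F}{\zeta/\kappa-1},\qquad\text{that is,}\qquad P=b+\frac1n,\tag{27}
$$

up to the first point $X_2$ where $Z=0$. Then take $M=0$, up to the point $X_3$ where $\xi=0$. For each of these two arcs in turn, solve the Goursat problem with data on the arc and on the incoming characteristic through its initial point.

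**(III)** Solve the mixed problem in the angle between the incoming characteristic through $X_3$ and the part of the cone $\xi=0$ that precedes $X_3$. The boundary condition on the cone is $M=0$.

The set $\Sigma$ consists of the axis segment, the two arcs, and this part of the cone.

**Lemma 4.** *The three stages can be completed. The resulting solution covers $\{2s_0\le s\le n,\ 0\le\xi\le1\}$. It is continuous, and it is smooth on each side of the incoming characteristics through $X_1,X_2,X_3$. Uniformly in $n$, it satisfies (23) and*

$$
0\le M\le5,\qquad Z\le C,\qquad s-a\le Cg(a).\tag{28}
$$

*On the cone, again uniformly in $n$,*

$$
\mu\ln(1/E)=(1+o(1))\,g(s)\qquad\text{as }s\to\infty.\tag{29}
$$

*Proof.* **Step 1: local solvability and continuation.** Each problem is locally solvable by the classical method of characteristics [13]. We recall the form of the argument that we need.

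Let $a'$ label the incoming characteristics. Cross-differentiating the four characteristic relations for $\mathbf U=(s,\xi,z,y)$ gives a semilinear system

$$
\mathbf U_{aa'}=\mathbf f(\mathbf U,\mathbf U_a,\mathbf U_{a'}).
$$

Picard iteration solves it in any of the four characteristic quadrants. In (III), normalize the cone to be $a+a'=\text{const}$. The boundary conditions become $s_{a'}=\kappa^2s_a$ and $z_{a'}=b_-Fs_{a'}$. With the characteristic relations, they express $\mathbf U_{a'}$ through $\mathbf U$ and $\mathbf U_a$.

By (14), $D_+\ln s_a=D_-\ln s_{a'}=\widetilde H$. The solution can therefore be continued, with nondegenerate coordinates, as long as $s,z,y,M,N$ remain bounded. It stays in $\xi\ge0$, because $D_-\xi<0$ at $\xi=0$. The outgoing characteristics are strictly ordered graphs over $\xi$, so the solution is single-valued in $(s,\xi)$.

We exhaust each stage by a continuously increasing family of determinate sets, starting from its corner. It suffices to show that the data in (II) are well defined and that (23) implies a strict improvement of itself.

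**Step 2: the data in (II).** Suppose that stage (I) is complete, with the stated bounds. At $X_1$, formula (27) gives $0<M<1$, and $Z=-g(n)+O(1)<0$. While $M\le6$, Lemma 1 applies, and the numerator in (27) exceeds $1/n$.

If $M$ reaches $5$, then (9) gives $D_+F>0$ and $D_+\zeta>1$, so $D_+M<0$. Hence

$$
0<M\le5,\qquad \zeta/\kappa-1\ge1/(5n),\tag{30}
$$

and the arc can be continued indefinitely. By (19) and (20) it reaches $Z=0$, and there $E\le Ce^{-g(n)/(2\mu)}$.

On the second arc, $D_+\zeta\le-2$ and $|D_+\ln E|\le C$. It therefore reaches the cone within an $s$-interval of length $1/2$. On it $Z=O(1)$, and $P-b=O(E+e^{-s/10})$ is small.

**Step 3: improvement of (23).** By (21) and Step 2, $0\le M\le5$ on $\Sigma$. By Lemma 2 this holds everywhere.

Along incoming characteristics, and also along the cone, where $M=0$, we have

$$
\frac{dZ}{ds}=b_-F-b\in[-bE-Ce^{-s/10},\,0].\tag{31}
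$$

Thus $Z\ge Z(X_3)\ge-C$ on the cone. By (19) and (20), $E\le Ce^{-g(a)/(2\mu)}$ on the cone and on the second arc. On the axis $P-b=-g'$. Now (24) gives

$$
|P-b|,\ |Q-b|\le\varepsilon(a):=C\sup_{\sigma\ge a}\Big(|g'(\sigma)|+\frac1\sigma+e^{-g(\sigma)/(2\mu)}\Big).\tag{32}
$$

Since $\varepsilon(a)\to0$, the right side is less than $\delta/2$ for large $s_0$.

We next bound $Z$ from above. Where $Z\ge0$, (19) and (20) give

$$
\ln(1/E)\ge\frac{g(a)}{\mu+C\varepsilon(a)}-C.\tag{33}
$$

Under (L1), this yields $E\le Cs^{-1-c}$.

Under (L2), we have $g=O(\ln s)$ and $g(a)=g(s)+O(1)$. Also

$$
se^{-g(s)/\mu}\le C\int_s^{2s}e^{-g/\mu}\le C,
$$

so $\varepsilon(a)\le Ca^{-1/2}$. Then (33) yields $E\le Ce^{-g(s)/\mu}$.

In both cases, wherever $Z\ge0$, $E$ is bounded by a fixed integrable function of $s$. From any point, follow the incoming characteristic forward to $\Sigma$. If it ends on the cone, continue along the cone to $X_3$. At the end of this path $Z\le C$, and integrating (31) gives $Z\le C$ at the starting point.

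By (19) and (20), $s-a\le Cg(a)<\delta s/2$. This improves (23) and proves (28).

On the cone we now have $Z=O(1)$. So (20) and (32) give $\mu\ln(1/E)=(1+o(1))g(a)$. Since $g'\to0$ and $s-a\le Cg(a)$, we have $g(s)=(1+o(1))g(a)$, which proves (29). ∎

### 5.4 Higher derivatives and the limit $n\to\infty$

We work in $\xi\le\xi_1$, where $G\le CE$. Put

$$
M_j=D_+^{j-1}M,\qquad N_j=D_-^{j-1}N .
$$

We call a quantity *subexponential* if, for every $\epsilon>0$, it is bounded by $C_\epsilon e^{\epsilon s}$ uniformly in $n$. Since $g(a)=o(a)$, (19), (20) and (28) give

$$
s-a,\quad \ln(1/E),\quad |Z|\ \le\ \epsilon s+C_\epsilon .\tag{34}
$$

**Lemma 5.** *All $M_j$ and $N_j$ are subexponential. Their jumps across the three distinguished incoming characteristics tend to zero as $n\to\infty$, uniformly for bounded $s$.*

*Proof.* **Step 1: the differentiated equations.** In this proof, a "polynomial" has coefficients that are smooth functions of $V=(\zeta,E,w)$, bounded with all their derivatives. The derivatives $D_\pm V$ are polynomials in $M,N$. By (13), so are $D_-M$ and $D_+N$. By (14),

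$$
D_-M_{j+1}=D_+(D_-M_j)-\widetilde H(M_{j+1}-D_-M_j).
$$

By induction, $D_-M_j$ is a polynomial in $N,M_1,\dots,M_j$. No higher derivative of $N$ occurs, and for $j\ge2$ the polynomial is affine in $M_j$.

Let $A_j$ be its derivative with respect to $M_j$. Then $A_{j+1}=A_j-\widetilde H$, and (13) gives

$$
A_j=M-jH+O_j(E).\tag{35}
$$

In the same way, $D_+N_j$ is a polynomial in $M,N_1,\dots,N_j$. For $j\ge2$ it is affine in $N_j$, with a bounded coefficient.

**Step 2: the $N_j$ and the terminal values of $M_j$.** On $\xi=\xi_1$ all $M_j$ and $N_j$ are bounded, by Lemma 3. Gronwall's inequality along outgoing characteristics, together with (34), shows inductively that every $N_j$ is subexponential.

An incoming characteristic in $\xi\le\xi_1$ ends on $\xi=\xi_1$, on one of the two arcs, or on the cone. On the first arc, $M_j$ is bounded by a power of $n\le s$, by (27) and (30). On the second arc $M_j=0$.

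On the cone we have $(1-\kappa^2)\partial_s=D_--\kappa^2D_+$, so

$$
M_1=0,\qquad \kappa^2M_{j+1}=D_-M_j-(1-\kappa^2)\partial_sM_j .
$$

By induction, $M_j$ is there a polynomial in $N_1,\dots,N_{j-1}$. Thus the terminal values of every $M_j$ are subexponential.

**Step 3: backward damping at every order.** We claim that, for $s\le s'$ on one incoming characteristic,

$$
-\int_s^{s'}A_j\le-\tfrac12(s'-s)+\epsilon s'+C_{j,\epsilon}\qquad\text{for all }\epsilon>0.\tag{36}
$$

First, (22) and (34) give $\int_s^{s'}E\le\epsilon s'+C_\epsilon$.

Next, $H$, $G$ and $D_-\ln E$ are bounded. For a small constant $c_1>0$, (26) therefore implies

$$
-D_-(M+c_1E)\ge(H-b_-G)(M+c_1E).
$$

Since $0\le M\le5$, we obtain

$$
\int_s^{s'}H\le C+\ln\frac1{E(s')}+C\int_s^{s'}E .
$$

By (34), this too has a bound of the form $\epsilon s'+C_\epsilon$ for every $\epsilon>0$.

Finally, (8), (18) and (25) give $N\ge B-C\delta-CE$. Hence

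$$
M+H=1-BF+N\ge\tfrac12-CE .
$$

By (35), $-A_j\le-\tfrac12+(j+1)H+C_jE$, and (36) follows.

**Step 4: conclusion.** Let $j\ge2$, and assume that $M_1,\dots,M_{j-1}$ are subexponential. Integrate the equation for $M_j$ backward from the terminal time $s_e$. By Step 2 and (36),

$$
|M_j(s)|\le Ce^{2\epsilon s_e-(s_e-s)/2}+C\int_s^{s_e}e^{2\epsilon s'-(s'-s)/2}\,ds'\le Ce^{2\epsilon s}
$$

for $\epsilon<1/8$. So $M_j$ is subexponential.

The $N_j$ are tangential derivatives on incoming characteristics, so they do not jump. The jumps of the $M_j$ satisfy

$$
D_-[M_j]=\overline A_j[M_j]+\sum_{i<j}c_{ij}[M_i].
$$

Here $\overline A_j$ is the mean of the two one-sided values of $A_j$, and the $c_{ij}$ are subexponential. For $j=1$ this uses the fact that $D_-M$ is quadratic in $M$. By (36) and induction,

$$
|[M_j](s)|\le C_je^{s_e/4-(s_e-s)/2}.
$$

On the three distinguished characteristics $s_e\ge n$, so the jumps tend to zero for bounded $s$. ∎

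For bounded $s$, the function $E$ is bounded below uniformly in $n$. Every partial derivative of $(z,y)$ is then a smooth function of $V$ and finitely many $M_j,N_j$. A subsequence of the solutions converges locally uniformly on $\{s\ge2s_0,\ 0\le\xi\le1\}$.

At each order, the piecewise derivatives are locally bounded and the measures carried by the jumps tend to zero. By induction on the order, all distributional derivatives of the limit are locally bounded. The limit is therefore a $C^\infty$ solution up to the cone, and it agrees with the solution of Lemma 3 near the axis. On the cone it satisfies (29) and

$$
P=b_-(1-E),\qquad |Q-b|\le\delta,\qquad w\ge s/5,\qquad E\ge e^{-s/20}.\tag{37}
$$

### 5.5 The region outside the light cone

**Lemma 6.** *The solution extends smoothly to $\{s\ge s_1,\ -1\le\xi\le1\}$ for some $s_1$.*

*Proof.* Put $v=-\xi\in[0,1]$. Then

$$
D_-v=v+\kappa E,\qquad D_+v=v+E/\kappa .\tag{38}
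$$

We solve the noncharacteristic Cauchy problem with data on $v=0$, toward increasing $v$. We work to the future of the incoming characteristic through $(s,\xi)=(2s_0,0)$, and below an arbitrary level of $s$. Assume provisionally that

$$
|P-b|\le1/8,\qquad |Q-b|\le1/8,\qquad w\ge s/7 .
$$

By (38), $E\,ds\le4\,dv$ along both families, so $\int E\,ds\le4$. We also have $\frac12-E\le F\le1$ and $b_\pm>1/3$. Hence (7) and (37) give $z,y\ge s/6-C$. This improves the assumption on $w$, and (7) also bounds $z,y$ from above for bounded $s$.

Here $\zeta\le0$ and $G\le E$. From (8) and $F=1-G(1-\zeta)$ we get

$$
|M|\le|P-b_-|+b_-E,\qquad |N|\le C(1+E).\tag{39}
$$

The last terms in (11) are thus at most $Ce^{-s/12}(1+E)$ in absolute value.

Consider an incoming characteristic that leaves the cone at $s=s_c$ with $E=E_c$. By (10), $|D_-\ln E|\le C(1+E)$, so $E\ge cE_c$ during the first unit of time. Then (38) and $v\le1$ give

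$$
e^{s-s_c}\le C/E_c,\qquad e^{s-s'}\le1/v(s')\quad\text{for }s_c<s'\le s .
$$

Let $\psi(v)$ be the supremum of $|P-b|+|Q-b|$ over $-v\le\xi\le0$. By (11) and (39),

$$
D_-|P-b|\le\tfrac14|P-b|+C\psi(v)E+Ce^{-s/12}(1+E).
$$

Integrating and using (37), we find

$$
|P-b|\le CE_c^{3/4}+C\int_0^v\psi(v')\,v'^{-1/4}\,dv' .
$$

For large $s_0$, (29) gives $E_c^{3/4}\le\delta$.

By (12), $N+b_+G>0$. The second equation in (11) therefore bounds $|Q-b|$ by $2\delta$ plus the supremum of $|P-b|$ along the backward outgoing characteristic. Consequently

$$
\psi(v)\le C\delta+C\int_0^v\psi(v')\,v'^{-1/4}\,dv' .
$$

Gronwall's inequality gives $\psi\le C\delta<1/16$. This improves the remaining assumptions. The state and its first derivatives stay bounded for bounded $s$, so the solution extends smoothly to $v=1$.

The bounding incoming characteristic reaches $v=1$ at some finite $s_1$. Since the cone is noncharacteristic, the inner and outer solutions join smoothly. ∎

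*End of the proof of Theorem 1.* We now have a smooth solution on $\{t\le0,\ 0<|t|+r\le R\}$, where $R=e^{-s_1}$. Choose smooth radial data at $t=0$, with the same entropy, that agree with this solution for $R/4\le r\le R/2$ and are constant and at rest for $r\ge R$.

The system is symmetrizable hyperbolic, so these data generate a smooth solution on a short interval $[t_0,0]$ [10]. By finite speed of propagation, the two solutions agree near $r=3R/8$ if $|t_0|$ is small. We use the first for $r<3R/8$ and the second for $r>3R/8$. This proves assertion 1.

Assertion 2 is (17). On the cone,

$$
s=-\ln(2|t|),\qquad u=\frac{E-1}{E+1},\qquad \Gamma=\tfrac12\big(E^{1/2}+E^{-1/2}\big),
$$

so assertion 3 follows from (29). ∎

**Remark.** The proof applies also to the ultra-relativistic equations with $p=e/3$, taking $\Theta=p^{1/4}$. In that case $\kappa\equiv\kappa_0$ and the error terms vanish.

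## 6 Sharpness of the implosion rate

The integral condition in (L2) cannot be weakened.

**Theorem 2.** *Consider a radial $C^2$ solution of (1), (3) with constant entropy on $\{t_0\le t<0,\ r\le|t|\}$. Suppose that its central temperature has the form (15), with $\ell'(s)=O(1/s)$. Then*

$$
\int^\infty e^{-\nu\ell(s)}\,ds<\infty,\qquad\text{equivalently}\qquad \int_{t_0}^0\big(|t|^\beta\Theta(t,0)\big)^\nu\,\frac{dt}{|t|}<\infty .
$$

*Proof.* We may assume $|t_0|\le1$. Constants may depend on the solution, but not on $s_0$ unless this is indicated.

**Step 1: an upper bound for $z$.** By (6), along incoming characteristics

$$
\frac{d}{dt}(z+b\ln r)=\frac{-k\lambda u-b(\lambda-u)}{r(1-\lambda u)} .
$$

The numerator is affine in $u$. It is negative at $u=0$, and it is nonpositive at $u=-1$ because $b_-\le b$. At $u=1$ it is negative whenever $b_+>b$, which holds for $w\ge w_1$, say.

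If $z+b\ln r>w_1$, then $w-\varphi>w_1$, so either $u\le0$ or $w>w_1$. In both cases the numerator is nonpositive. Backward incoming characteristics stay in the cone and reach $t=t_0$. Hence $z+b\ln r\le C$ throughout the cone. Since $2r=e^{-s}(1-\xi)$, this gives

$$
Z\le C\qquad\text{for }0\le\xi\le\tfrac12 .\tag{40}
$$

**Step 2: characteristic triangles.** For real $n>s_0$, let $\Omega_n$ be the triangle bounded by the axis, by $\mathcal O_{s_0}$, and by the incoming characteristic that reaches the axis at $s=n$. It is determinate, with $\Sigma$ its base, and it depends continuously on $n$. By (21), conditions (23) hold when $n$ is close to $s_0$.

As long as they hold, Lemma 2 gives $0\le M\le5$ and $|P-b|,|Q-b|\le C/a$. For $\xi\le1/2$, (19), (20), (40) and $|g(a)|\le C\ln a$ give $s-a\le C\ln a$. For $\xi\ge1/2$ we have $E\ge\xi\ge1/2$, and (19) gives $s-a\le C$.

For large $s_0$ these bounds improve (23), so they hold for all $n$. Applying (20) with $\varepsilon=C/a$, we obtain

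$$
Z+g(s)=\mu\ln(1/E)+O(1)\qquad\text{in }\Omega_n,\tag{41}
$$

uniformly in $n$.

**Step 3: integration along the last characteristic.** Put $Y=\exp((Z-b\xi)/\mu)>0$. By (22) and (41),

$$
D_-Y\le-cEY\le-c\,e^{-g(s)/\mu}.
$$

The incoming side of $\Omega_n$ starts on $\mathcal O_{s_0}$. There $s\le2s_0$, and $Y\le C(s_0)$ by (19) and (20). Integrating along this side up to the axis gives

$$
\int_{2s_0}^n e^{-g(s)/\mu}\,ds\le C(s_0)
$$

for all $n$. Since $g/\mu=\nu\ell+o(1)$, the theorem follows. ∎

**Corollary.**

1. *A radial isentropic $C^2$ solution in the backward light cone with*
$$
\Theta(t,0)=|t|^{-\beta}\,\big|\ln|t|\big|^{-\alpha}
$$
*near $t=0$ exists if and only if $\alpha>1/\nu$. For $d=3$ the condition is $\alpha>2/3$. When it holds, the solution can be chosen as in Theorem 1.*
2. *Let $W(t)\ge1$ be continuous, with $W(t)=|t|^{-o(1)}$ as $t\uparrow0$. Then there is a solution as in Theorem 1 with $\Gamma(t,|t|)\ge W(t)$ for all $t<0$ close to $0$.*

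*Proof.* For the first assertion, apply Theorems 1 and 2 to $\ell=\alpha\ln s$.

For the second, choose an increasing concave Lipschitz function $\ell_0$ on $\mathbb R$ such that $\ell_0(s)=o(s)$ as $s\to\infty$ and

$$
\ell_0(s)\ge\sqrt s+2\ln W(-e^{-s})\qquad\text{for large }s .
$$

Let $\ell$ be the convolution of $\ell_0$ with a normalized Gaussian. Since $\ell_0'\to0$, the function $\ell$ is admissible and $\ell-\ell_0\to0$. It satisfies (L1), and the assertion follows from (16) because $\nu\ge3/2$. ∎

## 7 Conclusion

We have shown that a smooth flow of a monatomic or diatomic Synge gas need not remain uniformly subluminal, even in the absence of shocks and vacuum. The velocity can tend to that of light in finite time, and the Lorentz factor can exceed any prescribed rate that grows more slowly than every power. We have also shown that $C^\infty$ regularity does not restrict implosions to a discrete set of rates. At the critical exponent there is an infinite-dimensional family. Among rates with $\ell$ admissible and $\ell'=O(1/s)$, those that occur for radial isentropic flows are characterized by one integral condition.

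The initial data are obtained from the prescribed central temperature, and we do not claim that these solutions are stable. The results of [6] for the classical equations suggest that suitable perturbations produce a shock first. Whether $C^\infty$ data can make the Lorentz factor of a Synge gas grow like a power of $1/|t|$ is not decided here.

## Appendix. The solution near the axis

*Proof of Lemma 3.* With $I=\rho\sinh\varphi$ and $J=f\cosh\varphi$, system (2) becomes

$$
\partial_rI+\frac krI=-\partial_t(\rho\cosh\varphi),\qquad \partial_rJ=-\partial_t(f\sinh\varphi).\tag{42}
$$

On $r=0$ we have $I=0$, and $J$ is determined by (15).

Fix a small $t_1<0$. Measure $t-t_1$ and $r$ in units of $|t_1|$, and measure $\rho$ and $f$ in units of their prescribed values at $(t_1,0)$. Put $\tilde\theta=\theta-\theta(t_1,0)$.

By (4), as $t_1\to0$ the rescaled $\rho$ and $f$ converge to $e^{3\tilde\theta}$ and $e^{\tilde\theta}$, uniformly on a complex disc. Hence $\rho\cosh\varphi$ and $f\sinh\varphi$ are holomorphic functions of $(I,J)$ near $(0,1)$, with radii and bounds independent of $t_1$. Since $\ell$ is admissible, the rescaled data are also holomorphic and uniformly bounded on a fixed disc.

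Expand $I$ and $J$ in powers of $r$. The recursion for the coefficients is that of the Cauchy–Kovalevskaya theorem for (42) without the term $kI/r$, with one change: the equation for the coefficient of $r^{j+1}$ in $I$ is divided by $j+1+k$ instead of $j+1$. The usual majorant therefore still dominates the series. It converges in a polydisc, with radius and bounds independent of $t_1$.

By uniqueness of the series, the solutions for different $t_1$ agree on overlaps. The symmetry $(r,I)\mapsto(-r,-I)$ shows that $u$ is odd and $\Theta$ is even in $r$, so the solution is analytic in Cartesian coordinates. For $\xi_1$ close to $1$, Cauchy's estimates in the rescaled variables give the stated bounds. ∎
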